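\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}

\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{rem}[theor]{Remark}
\newtheorem{termin}[theor]{Terminology and notation}
\numberwithin{equation}{section}

\newcommand{\bS}{\mathbf{S}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Nor}{\mathrm{Nor}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}

\title[Limit laws of random semigroups]
{Limit laws and automorphism groups \\ of random semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
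The class of all finite semigroups is shown to have a first-order zero-one law, whether multiplication tables or isomorphism types are counted. The first step is a proof of the old conjecture that almost all finite semigroups are 3-nilpotent: the exceptions of order $n$ form a proportion $n^{-(2+o(1))n}$ under both ways of counting. Almost all finite semigroups are also rigid. If one conditions on the presence of symmetry, for example on a given finite group embedding in the automorphism group, then the automorphism group has an explicit limiting distribution with rational probabilities, and a logical limit law holds. The nonrigid semigroups have a zero-one law of their own.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

\noindent
The asymptotic theory of finite relational structures has three basic results. Almost all structures are rigid, provided that some arity exceeds one. First-order logic has a zero-one law \cite{Fag, Gleb}. And the rare nonrigid structures form a hierarchy of classes with rational limiting probabilities and logical limit laws. The last result is due to Ahlman and Koponen \cite{AK}, who built on Cameron's work on graphs \cite{Cam}; see also \cite{Kop}.

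Much less is known for classes defined by axioms, since one must first find out what a typical member looks like. Partial orders are the classical success, with the structure theorem of Kleitman and Rothschild \cite{KR}, the rigidity theorem of Pr\"omel \cite{Pro} and the zero-one law of Compton \cite{Com}. Function symbols bring a further difficulty. Almost all binary operations are rigid \cite{Fre}, but they do not even have a limit law \cite{CHS}.

Here we prove all three results for \emph{associative} binary operations. A semigroup $S$ is \emph{3-nilpotent} if all products $xyz$ are equal. In 1976 Kleitman, Rothschild and Spencer \cite{KRS} stated that almost all labelled semigroups are 3-nilpotent. Their paper gives an outline of an argument, and the later literature treats the statement as a conjecture, both for labelled semigroups and for isomorphism types \cite{DM, DFM}. Within the 3-nilpotent class there are exact counting formulas \cite{DM}, and Grillet \cite{Gri} showed that almost all members are rigid. (The corresponding conjecture for groups, that almost all are 2-groups of class two, was recently proved in \cite{LQ, SX}. We do not use those results.)

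Let $\bS_n$ be the set of semigroups with universe $[n]=\{1,\dots,n\}$. A proportion is \emph{labelled} if it refers to members of $\bS_n$ and \emph{unlabelled} if it refers to their isomorphism types.

\begin{theor}\label{t:nil}
The proportion of semigroups of order $n$ that are not 3-nilpotent, labelled or unlabelled, is
\[
\exp\big(-2n\ln n+O(n\sqrt{\ln n})\big).
\]
\end{theor}

\noindent
A class has a \emph{limit law} if, for every first-order sentence, the proportion of its $n$-element members that satisfy the sentence converges as $n\to\infty$. It has a \emph{zero-one law} if every such limit is 0 or 1. For a fixed integer $d\ge 0$ put
\[
\Lambda_d=\Lambda_d(n)=\sum_{m=1}^{n-d} m\binom{n}{m}\,m^{(n-d-m)^2}.
\]

\begin{theor}\label{t:01}
(i) Almost all finite semigroups, labelled or unlabelled, are rigid. We have $|\bS_n|\sim\Lambda_0$, and the number of isomorphism types of order $n$ is asymptotic to $\Lambda_0/n!$.\\
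(ii) The class of finite semigroups has a labelled and an unlabelled zero-one law. The almost sure theory is the same in both cases, and it is decidable.
\end{theor}

\noindent
The last theorem needs some notation. The \emph{support} of a permutation group is the set of points that it moves. We identify a permutation group $H$ with its restriction to its support $\Omega$, so the trivial group acts on the empty set. Let $p=|\Omega|$, let $q$ and $s$ be the numbers of orbits of $H$ on $\Omega$ and on $\Omega^2$, and let $d=p-q$. Note that $p\le 2d$. Let $\Nor(H)$ be the normaliser of $H$ in $\Sym(\Omega)$. The \emph{2-closure} $\bar H$ consists of the permutations of $\Omega$ that preserve each orbit of $H$ on $\Omega^2$, and $H$ is \emph{2-closed} if $H=\bar H$.

Let $\cC$ be a nonempty class of finite permutation groups that is closed under isomorphism of permutation groups and under 2-closure. Two examples are the groups that contain a copy of a given abstract group, and the groups that move at least a given number of points. Among the 2-closed members of $\cC$ keep those with the least $d$, among these the ones with the greatest $p+s-q^2$, and among these the ones with the greatest $p$. What remains are finitely many permutation groups $H_1,\dots,H_l$, up to isomorphism.

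\begin{theor}\label{t:hier}
Consider the finite semigroups $S$ with $\Aut(S)\in\cC$.\\
(i) Almost all of them are 3-nilpotent and have $\Aut(S)$ isomorphic, as a permutation group, to one of $H_1,\dots,H_l$. The limiting probability of $H_i$ is proportional to $1/|\Nor(H_i)|$ in the labelled case and to $|H_i|/|\Nor(H_i)|$ in the unlabelled case.\\
(ii) They have a labelled and an unlabelled limit law, and every limit is a sum of some of the rational probabilities in~(i).
\end{theor}

\noindent
Taking for $\cC$ all nontrivial groups, or all groups that contain a copy of $G$, we get:

\begin{cor}
The following hold in both the labelled and the unlabelled case.\\
(i) Almost all nonrigid semigroups have exactly one nontrivial automorphism, a transposition. The class of nonrigid semigroups has a zero-one law.\\
(ii) For every finite group $G$, among the semigroups of order $n$ such that $G$ embeds in $\Aut(S)$, the proportion with $\Aut(S)\cong G$ converges to a rational number.
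\end{cor}

\begin{rem}
The zero-one law is more delicate than the relational one. In a typical semigroup the equation $xz=b$, with $x\notin S^2$ and $b\in S^2\setminus\{0\}$, has about $2\ln n$ solutions $z$. This is so close to a threshold that for every $j$ some such equation has exactly $j$ solutions. In particular the almost sure theory is not $\aleph_0$-categorical, unlike the limit theories of \cite{AK}.
\end{rem}

\noindent
The article is organised as follows. Section~\ref{s:est} counts 3-nilpotent semigroups. Section~\ref{s:upper} proves the labelled case of Theorem~\ref{t:nil}. It starts from a minimal generating set, an idea that we attribute to \cite{KRS}. The main point is that the rows and columns of $o(n)$ generators can be recorded at almost no extra cost, after which associativity severely restricts every other entry. Section~\ref{s:aut} treats automorphisms. Its plan, to bound the support and then compare groups by their numbers of orbits, comes from \cite{AK, Cam}. Section~\ref{s:logic} proves the limit laws by means of a predimension, in the tradition of Shelah and Spencer \cite{SS}, Hrushovski \cite{Hru}, and Baldwin and Shelah \cite{BS}. As in Laskowski's work \cite{Las}, genericity of an extension is deduced from the predimension. The new ingredient there is a penalty for equations with few solutions. All semigroups are labelled until Section~\ref{s:unl}.

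\begin{termin}
For $a\in S$, the \emph{translations} by $a$ are the maps $\lambda_a(x)=ax$ and $\rho_a(x)=xa$. The subsemigroup generated by $U$ is $\langle U\rangle$, and $S^2$ is the set of all products. The \emph{dual} of a statement is obtained by reversing the multiplication. The set of 3-nilpotent members of $\bS_n$ is $\bN_n$. We always assume that $n$ is large enough. For saturated models and back-and-forth arguments see \cite{Mar}.
\end{termin}

\section{Asymptotic estimates of the number of 3-nilpotent semigroups}\label{s:est}

\noindent
This section collects the elementary estimates on which all later comparisons rest.

Let $B\subseteq[n]$, let $0$ denote a chosen element of $B$, let $X=[n]\setminus B$ and let $f:X^2\to B$. Define $S(B,0,f)$ by $xy=f(x,y)$ for $x,y\in X$, all other products being $0$. This is a 3-nilpotent semigroup. Every $S\in\bN_n$ arises from exactly one triple $(B,0,f)$ in which $f$ takes all values in $B\setminus\{0\}$, namely the one with $B=S^2$. The number of all triples is $\Lambda_0$.

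For real $x\in[1,n]$ let $\phi(x)=(n-x)^2\ln x$, and let $L=L(n)$ be the maximum of $\phi$; we put $L(0)=0$. We have $\phi'(x)=(n-x)\psi(x)$, where $\psi(x)=(n-x)/x-2\ln x$ is strictly decreasing. So $\phi$ increases up to the unique zero $\mu$ of $\psi$ and then decreases. It follows that
\begin{equation}\label{e:L}
\mu\sim\frac{n}{2\ln n},\qquad L=n^2\big(\ln n-\ln\ln n+O(1)\big),
\end{equation}
and that $\phi''(x)\sim-4\ln^2 n$ for $x\sim\mu$. Since $(n-a-x)/(n-x)\le(n-a)/n$, we also have
\begin{equation}\label{e:scale}
L(n-a)\le(1-a/n)^2L\qquad(0\le a\le n).
\end{equation}
Call an integer $m$ \emph{central} if $|m-\mu|\le\sqrt n$. In this range $\psi'=O(\ln^2 n/n)$. Hence, for fixed $d$,
\begin{equation}\label{e:crit}
\frac{n-d-m}{m}=2\ln m+o(1)\quad\text{uniformly for central } m.
\end{equation}

\begin{lem}\label{l:nil}
(i) For fixed $d$ we have $\Lambda_d=\exp(L-2dn\ln n+O(n\ln\ln n))$. The terms with noncentral $m$ contribute at most $\exp(L-n\ln^2 n)$.\\
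(ii) $|\bN_n|\sim\Lambda_0$ and $|\bN_n|=\exp(L+O(n))$.
\end{lem}

\noindent
{\bf Proof.}
For $m=\lfloor\mu\rfloor$ we have $\phi(m)=L-O(\ln^2 n)$, and this term gives the lower bound in~(i). The upper bound follows from \eqref{e:L}, \eqref{e:scale} and $m\binom nm\le n2^n$. For noncentral $m$ we have $\phi(m)\le\max\phi(\mu\pm\sqrt n)=L-(2+o(1))n\ln^2 n$, which gives the rest of~(i). For central $m$, the proportion of maps $f$ that miss a value is at most $m(1-1/m)^{(n-m)^2}=o(1)$. This proves~(ii).
\hfill$\square$

\section{Upper bounds of the number of other semigroups}\label{s:upper}

\noindent
Here we prove Theorem~\ref{t:nil} for labelled semigroups. Proposition~\ref{p:code} shows that each of two kinds of irregularity has a price, and Lemma~\ref{l:zero} shows that a semigroup without irregularities is 3-nilpotent.

Throughout the section $\eps=(\ln n)^{-1/2}$. For $S\in\bS_n$, the letter $X$ denotes a generating set that is minimal under inclusion, and we put $Y=S\setminus X$ and $k=|Y|$. By minimality,
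\begin{equation}\label{e:min}
ab\in Y\cup\{a,b\}\quad\text{for all } a,b\in X.
\end{equation}
The left translations by the elements of a set $U$ determine $\langle U\rangle$ and, by composition, the left translation by each element of $\langle U\rangle$. The same holds on the right. In particular, $S$ is determined by the maps $\lambda_x$ with $x\in X$. We refer to the pairs in $X^2$ as \emph{cells}.

\begin{defin}
The pair $(S,X)$ is \emph{tame} if
\begin{itemize}
\item[(T1)] $\sqrt n\le k\le\eps n$, and
\item[(T2)] for all maps $g,h:X\to S$, fewer than $\eps n^2$ cells $(a,b)$ satisfy $ab\in\{a,b,g(a),h(b)\}$.
\end{itemize}
\end{defin}

\begin{lem}\label{l:tame}
At most $\exp(L-n^2)$ members of $\bS_n$ belong to a pair $(S,X)$ that is not tame.
\end{lem}

\noindent
{\bf Proof.}
There are at most $2^n$ choices of $X$, and we count the choices of $(\lambda_x)_{x\in X}$. If $k>\eps n$ there are at most $n^{(1-\eps)n^2}$. If $k<\sqrt n$ there are at most $(k+2)^{n^2}n^{kn}$, by~\eqref{e:min}. If (T2) fails, we specify $g$ and $h$, say for each cell which of the four alternatives holds (if any), and list the remaining entries. This gives at most $n^{2n}5^{n^2}n^{(1-\eps)n^2}$ choices. The total is at most $\exp(n^2(\ln n-\sqrt{\ln n}+O(1)))$. Now use~\eqref{e:L}.
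\hfill$\square$

\begin{defin}
A map $S\to S$ is \emph{flat} on a set $C$ if its restriction to $C$ is constant or is the identity. The set $C$ is \emph{$U$-flat} if $\lambda_u$ and $\rho_u$ are flat on $C$ for every $u\in U$. A \emph{frame} of a tame pair $(S,X)$ is a set $U\subseteq X$ with $|U|\le3\eps n$ such that
\begin{itemize}
\item[(F1)] $Y\subseteq\langle U\rangle$;
\item[(F2)] for some $u\in U$, the map $\rho_u$ is flat on no subset of $X$ with more than $2\eps n$ elements;
\item[(F3)] if $Y$ is $U$-flat, then $Y$ is $X$-flat.
\end{itemize}
The \emph{defect} of $U$ is $k-m$, where $m$ is the largest size of a $U$-flat subset of $Y$.
\end{defin}

\noindent
A map cannot be both constant and the identity on two points. Therefore
\begin{equation}\label{e:union}
\text{if $C$ and $C'$ are $U$-flat and $|C\cap C'|\ge2$, then $C\cup C'$ is $U$-flat.}
\end{equation}

\begin{lem}\label{l:frame}
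Every tame pair has a frame.
\end{lem}

\noindent
{\bf Proof.}
Write each $y\in Y$ as a shortest word $x_1\cdots x_j$ in $X$. Put $x_1$ into $U$, and also $x_2\cdots x_j$ if this element lies in $X$. By induction on $j$ we get (F1), using at most $2k$ generators. Some $u\in X$ is as in (F2), since otherwise more than $2\eps n|X|\ge\eps n^2$ cells would contradict (T2). Add this $u$ to $U$. Finally, if $Y$ is not $X$-flat, add one generator that witnesses this.
\hfill$\square$

\begin{defin}
A \emph{line} is a row $\{x\}\times X$ or a column $X\times\{x\}$, where $x\in X$. It is \emph{thin} if there is $c\in S$ such that all but at most $2\eps n$ of its cells $(a,b)$ satisfy $ab\in\{a,b,c\}$. The column of $b$ is \emph{sorted} if $a\mapsto ab$ is nondecreasing, in the usual order of $[n]$, on $\{a\in X:ab\in Y\}$. A line is \emph{cheap} if it is thin or sorted.
\end{defin}

\noindent
Sorted columns are needed only in Section~\ref{s:unl}. The entries of a given line can be chosen in at most $n4^nn^{2\eps n}$ ways if it is thin and, by \eqref{e:min}, in at most $3^n4^n$ ways if it is sorted.

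\begin{prop}\label{p:code}
Let $t\ge0$ and $0\le j\le3$. Consider the $S\in\bS_n$ that belong to a tame pair with a frame of defect $t$ and with at least $j$ cheap lines. Their number is at most
\[
\exp\big(L-(2t+j)\,n\ln n+O((t+1)\,\eps n\ln n)\big),
\]
where the implied constant is absolute.
\end{prop}

\noindent
{\bf Proof.}
Let $U$ be the frame and let $B$ be a largest $U$-flat subset of $Y$, so that $m=|B|=k-t$. If $m\ge2$, let $R$ be the set of $x\in X$ such that $B\cup\{x\}$ is $U$-flat; otherwise let $R=\emptyset$. By \eqref{e:union} the set $B\cup R$ is $U$-flat, so $|R|\le2\eps n$ by (F2). We describe $S$ in four steps.

\emph{Step 1.} Specify $X$, $U$, $B$, $R$, and $j$ cheap lines with their entries. There are $\exp(O(\eps n\ln n))$ possibilities.

\emph{Step 2.} Specify the restrictions of $\lambda_u$ and $\rho_u$ to $Y$, for all $u\in U$. Each of them is flat on $B$, so has at most $(n+1)n^t$ possibilities. In total there are $\exp(O((t+1)\eps n\ln n))$.

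\emph{Step 3.} Specify the remaining entries in the rows and columns of $U\cup R$. This concerns at most $10\eps n^2$ cells, each with at most $k+2$ possible values.

Now the translations by elements of $U$ are completely known. By (F1), so are the translations by elements of $Y$.

\emph{Step 4.} It remains to specify $ab$ for cells with $a,b\notin U\cup R$. Let $u\in U$. We know $bu$, and it lies in $Y\cup\{b,u\}$. If $bu\ne b$, then $\rho_{bu}$ is known, and hence so is
\[
\rho_u(ab)=\rho_{bu}(a).
\]
If $bu=b$, then $ab$ is a fixed point of $\rho_u$. Dually, either we know $\lambda_u(ab)$ or we know that $\lambda_u$ fixes $ab$. Let $C$ be the set of elements of $Y\cup\{a,b\}$ that satisfy all these conditions in place of $ab$. Then $C$ is determined by Steps 1--3, it contains $ab$, and it is $U$-flat. In particular $|C|\le m+2$.

If $|C\cap B|\ge2$, then $B\cup C$ is $U$-flat by \eqref{e:union}. The maximality of $B$ and the fact that $a,b\notin R$ then give $C\subseteq B$. If $|C\cap B|\le1$, then $|C|\le t+3$. Thus $|C|\le m$ unless $t+3>m$. In the latter case $t>(k-3)/2$, so $\eps t\ge2$ by (T1). In all cases
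\[
|C|\le m+\eps t.
\]

Let $M$ be the number of cells treated in Steps 3 and 4, which are the cells outside the $j$ lines of Step 1. Then $n^2/2\le M\le(n-k)^2-j(n-k)+3$. At most $20\eps M$ of these cells have up to $m+t+2$ possible values, and the others have at most $m+\eps t$. By the inequality of arithmetic and geometric means, Steps 3 and 4 have at most $\kappa^M$ outcomes, where
\[
\kappa=k-t+41\eps(t+1).
\]
Here $1\le\kappa\le2\eps n$, so $(n-\kappa)^2\ln\kappa\le L$. Using $t\le k\le\eps n$ we get
\[
M\ln\kappa\ \le\ \frac{M}{(n-\kappa)^2}\,L\ \le\
\Big(1-\frac{2t+j}{n}+O\Big(\frac{(t+1)\eps}{n}\Big)\Big)L.
\]
Since $L=(1+O(\eps))n^2\ln n$, the proposition follows.
\hfill$\square$

\begin{lem}\label{l:zero}
Suppose that $(S,X)$ is tame and $Y$ is $X$-flat. Then $S$ is 3-nilpotent, or there are both a thin row and a thin column.
\end{lem}

\noindent
{\bf Proof.}
Fix $y_0\in Y$ and put $l(x)=xy_0$ and $r(x)=y_0x$. Call $z\in X$ \emph{right neutral} if $\rho_z$ is the identity on $Y$; otherwise $Yz=\{r(z)\}$. Define \emph{left neutral} dually. We prove three claims. Their duals hold as well, since tameness is self-dual.

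(a) \emph{If $z$ is right neutral, then $bz\in Y$ for at most $2\eps n$ generators $b$. In particular the column of $z$ is thin.}
Let $bz\in Y$ and $a\in X$. Either $ab\in\{a,b\}$, or $ab\in Y$ and $ab=abz=a(bz)\in\{l(a),bz\}$. Now apply (T2) with $g=l$ and $h(b)=bz$.

(b) \emph{If $xy=x$ for some $x,y\in X$, then some column is thin.}
By (a) we may assume that $y$ is not right neutral. Whenever $ax\in Y$ we then have $ax=(ax)y=r(y)$. So the column of $x$ is thin.

(c) \emph{If $xy=x$ for some $x,y\in X$, then some row is thin.}
By the duals of (a) and (b) we may assume that $x$ is not left neutral and that $yb\ne b$ for all $b\in X$. Then $yb\in Y\cup\{y\}$, so $xb=x(yb)\in\{l(x),x\}$ for all $b\in X$. So the row of $x$ is thin.

By (b), (c) and their duals we may now assume that every product of two generators lies in $Y$. By (a) and its dual, no generator is neutral on either side. Hence $l(x)=xyz=r(z)$ for all $x,y,z\in X$, and all products of three generators equal one element $0$. This element is the cube of every generator, so $0\in Y$ by the minimality of $X$. Therefore $x0=l(x)=0$ for every $x\in X$, and all longer products of generators equal $0$ too.
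\hfill$\square$

\medskip\noindent
{\bf Proof of Theorem~\ref{t:nil} in the labelled case.}
Let $S\in\bS_n\setminus\bN_n$. By Lemmas~\ref{l:tame} and~\ref{l:frame} we may assume that $S$ belongs to a tame pair with a frame, of defect $t$ say. If $t=0$, then there are two cheap lines, by (F3) and Lemma~\ref{l:zero}. Summing Proposition~\ref{p:code} over $(t,j)=(0,2),(1,0),(2,0),\dots$ gives
\[
|\bS_n\setminus\bN_n|\le\exp\big(L-2n\ln n+O(n\sqrt{\ln n})\big).
\]
On the other hand, adjoining an identity to the members of $\bN_{n-1}$ shows, with $m=\lfloor\mu\rfloor$, that
\begin{equation}\label{e:lower}
|\bS_n\setminus\bN_n|\ge m^{(n-1-m)^2}=\exp\big(L-2n\ln n+O(n\ln\ln n)\big).
\end{equation}
Now compare with Lemma~\ref{l:nil}(ii).
\hfill$\square$

\medskip\noindent
In particular we have
\begin{equation}\label{e:total}
|\bS_n|\sim\Lambda_0\quad\text{and}\quad|\bS_n|=\exp(L+O(n)).
\end{equation}

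\section{Semigroups with prescribed automorphisms}\label{s:aut}

\noindent
In this section we prove the labelled case of Theorem~\ref{t:hier}(i). The fixed points of a group of automorphisms form a subsemigroup (or the empty set), and this lets us apply Theorem~\ref{t:nil} to it. We first bound the support.

\begin{lem}\label{l:support}
For every $C$ there is $p_0$ such that $\sum|\Aut(S)|\le\exp(L-Cn\ln n)$, where the sum is over all $S\in\bS_n$ for which $\Aut(S)$ moves more than $p_0$ points.
\end{lem}

\noindent
{\bf Proof.}
Suppose that $\Aut(S)$ moves $p$ points. It has at most $p/2$ orbits on them, so by Burnside's lemma some automorphism $\sigma$ moves $a\ge p/2$ points. Then $|\Aut(S)|\le n^{2a}$, and given $a$ there are at most $n^a$ choices of $\sigma$. Put $\theta=1-(1-a/n)^2$, so that $\theta\ge a/n$. Given $\sigma$, the semigroup is determined by the subsemigroup of fixed points and by one product from each orbit of $\sigma$ on the remaining $\theta n^2$ pairs. These orbits have size at least two. By \eqref{e:scale} and \eqref{e:total}, the number of semigroups that admit $\sigma$ is at most
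\[
\exp\big((1-\theta)L+O(n)+\tfrac12\theta n^2\ln n\big)\le\exp\big(L-\tfrac13an\ln n+O(n)\big).
\]
Multiply by $n^{3a}$ and sum over $a>p_0/2$.
\hfill$\square$

\medskip\noindent
Now let $H\le\Sym([n])$ have support $\Omega$ of fixed size $p$, and let $q,s,d$ be as in the introduction. Let $\bS_n(H)=\{S\in\bS_n:H\le\Aut(S)\}$. Call $S$ \emph{$H$-standard} if $S=S(B,0,f)$, where $B=S^2$ is disjoint from $\Omega$ and $f$ is constant on the orbits of $H$ on $X^2$.

\begin{prop}\label{p:standard}
We have $|\bS_n(H)|\sim\mu^{s-q^2}\Lambda_d$. Almost all $S\in\bS_n(H)$ are $H$-standard, have central $|S^2|$, and satisfy $\Aut(S)=\bar H$.
\end{prop}

\begin{lem}\label{l:standard}
At most $\exp(L-(2d+\frac14)n\ln n)$ members of $\bS_n(H)$ are not $H$-standard.
\end{lem}

\noindent
{\bf Proof.}
Let $S\in\bS_n(H)$ and let $F$ be its subsemigroup on $[n]\setminus\Omega$. Then $S$ is determined by $F$, the $p^2$ products inside $\Omega$, and the restrictions of $\lambda_x$ and $\rho_x$ to $F$, where $x$ runs through any set of representatives of the orbits on $\Omega$. By \eqref{e:scale} and \eqref{e:total} this gives at most
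\[
|\bS_{n-p}|\,n^{2qn+p^2}\le\exp\big(L-(2d-o(1))n\ln n\big)
\]
possibilities. So we may discard any case in which the count for $F$, or for one of the $2q$ maps, drops by a factor $n^{(1/3-o(1))n}$.

By Theorem~\ref{t:nil} and Lemma~\ref{l:nil} we may assume that $F$ is 3-nilpotent and that $B=F^2$ has size $m\sim\mu$. Then there are only $e^{O(n)}$ maps $B\to[n]$. Put $V=F\setminus B$. We may also assume the following two statements and their duals.
\begin{itemize}
\item[(a)] There are no distinct $v,v'\in V$ and $\tau:B\to[n]$ such that $v'u=\tau(vu)$ for all $u\in V$.
\item[(b)] For each $v\in V$, fewer than $n/3$ elements $u\in V$ satisfy $vu=0$.
\end{itemize}
Indeed, for a uniformly random map $V^2\to B$ they fail with probability at most $e^{O(n)}m^{-|V|}$ and $e^{O(n)}m^{-n/3}$, respectively.

Let $x\in\Omega$. Suppose that $xw=y\in\Omega$ for some $w\in F$. Then $yv=x(wv)$ for all $v\in F$. So the restriction of $\lambda_y$ to $F$ is determined by $F$, $w$ and the restriction of $\lambda_x$ to $B$, and it has only $e^{O(n)}$ possibilities. We discard this case and its dual. Thus $F$ is an ideal of $S$.

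Let $v\in V$. If $v'=xv\in V$, then $v'u=x(vu)$ for all $u\in V$, so $v'=v$ by (a). Hence $xv\in B\cup\{v\}$, and dually $vx\in B\cup\{v\}$. Suppose that $xv=v$. If $u\in V$ and $ux\ne u$, then $uv=(ux)v=0$. By the dual of (b), $\rho_x$ therefore fixes at least $n/2$ points of $F$. We discard this case and its dual. Now $xV\cup Vx\subseteq B$. Moreover $x(uu')=(xu)u'=0$ for all $u,u'\in F$, because $xu\in B$; for $u\in B$ this membership follows from $x(ww')=(xw)w'\in F^2$. Together with the dual argument, this gives $SB=BS=\{0\}$ and $\Omega F\cup F\Omega\subseteq B$.

Finally let $x,y\in\Omega$ and $z=xy$. Then $zv=x(yv)=0$ for all $v\in F$. By (b), $z\notin V$. If $z\in\Omega$, then $\lambda_z$ is constant on $F$, and we discard this case. So $S^2=B$. Since $H$ fixes $B$ pointwise, $S$ is $H$-standard.
\hfill$\square$

\medskip\noindent
{\bf Proof of Proposition~\ref{p:standard}.}
If $B\cap\Omega=\emptyset$ and $|B|=m$, then the number of orbits of $H$ on $X^2$ is
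\[
(n-m-p)^2+2q(n-m-p)+s=(n-d-m)^2+s-q^2.
\]
So the number of triples $(B,0,f)$ with $B\cap\Omega=\emptyset$ and $f$ invariant is
\[
\sum_m m\binom{n-p}{m}\,m^{(n-d-m)^2+s-q^2}.
\]
By Lemma~\ref{l:nil}(i) only central $m$ matter. For these, $m\sim\mu$, $\binom{n-p}{m}\sim\binom nm$, and almost all invariant $f$ are onto. Hence the number of $H$-standard semigroups is asymptotic to $\mu^{s-q^2}\Lambda_d$. By Lemmas~\ref{l:nil} and~\ref{l:standard}, the same is true of $|\bS_n(H)|$.

Every $H$-standard semigroup admits $\bar H$. Suppose that its automorphism group $J$ is larger. By Lemma~\ref{l:support} we may assume that $J$ has bounded support, so the formula just proved applies to $J$. The number of orbits of $J$ on $[n]$ is $n-d(J)$. If $d(J)>d$, then $|\bS_n(J)|\le n^{-(2-o(1))n}|\bS_n(H)|$, and there are only $n^{O(1)}$ such groups $J$. Otherwise $J$ has the same orbits on $[n]$ as $H$, and $s(J)<s$ because $J\not\le\bar H$. Then $|\bS_n(J)|=O(|\bS_n(H)|/\mu)$, and there are only boundedly many such groups. So both cases are negligible.
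\hfill$\square$

\medskip\noindent
{\bf Proof of Theorem~\ref{t:hier}(i) in the labelled case.}
A permutation group $H$ with support of size $p$ has $(1+o(1))\,n^p/|\Nor(H)|$ copies in $\Sym([n])$. If $H$ is 2-closed, then by Proposition~\ref{p:standard} the number of $S\in\bS_n$ whose automorphism group is a copy of $H$ is asymptotic to
\begin{equation}\label{e:type}
\frac{n^p\mu^{s-q^2}\Lambda_d}{|\Nor(H)|}\ \sim\
\frac{n^{p+s-q^2}\,\Lambda_d}{(2\ln n)^{s-q^2}\,|\Nor(H)|},
\end{equation}
and almost all of them are 3-nilpotent. If $H$ is not 2-closed, then the same proposition shows that the number is negligible compared with \eqref{e:type} for $\bar H$.

Since $\cC$ contains a 2-closed group, Lemma~\ref{l:support} allows us to consider only supports of bounded size, and hence finitely many $H$. Among the 2-closed $H\in\cC$, the expression \eqref{e:type} has the largest order of magnitude exactly for $H_1,\dots,H_l$. These groups share the values of $p$, $q$ and $s$, so their counts are asymptotically proportional to $1/|\Nor(H_i)|$.
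\hfill$\square$

\section{Logical limit laws}\label{s:logic}

\noindent
The limit laws reduce to a zero-one law for a random function. Fix $q,r\ge0$ and put $w=q+r$. We consider structures with two sorts $X$ and $B$, a function $f:X^2\to B$, a constant $0$ of sort $B$, and $w$ further constants, $q$ of sort $X$ and $r$ of sort $B$. In the random structure $\cR(N,m)$ we have $|X|=N$ and $|B|=m$, the constants are fixed distinct elements, and $f$ is uniformly random.

\begin{theor}\label{t:function}
There is a complete, recursively axiomatised theory $T$ such that every sentence of $T$ holds in $\cR(N,m)$ with probability tending to 1, whenever $m\to\infty$ and $N/m=2\ln m+o(1)$.
\end{theor}

\noindent
We first explain how this gives the results on semigroups.

\medskip\noindent
{\bf Proof of Theorem~\ref{t:hier}(ii) in the labelled case.}
By part~(i) it suffices to prove a zero-one law for $\bS_n(H)$, where $H$ is a fixed 2-closed group. By Proposition~\ref{p:standard} we may fix a central $m$, fix $B$ and $0$, and let $f$ be a uniformly random $H$-invariant map, provided that our conclusion is uniform in $m$.

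Keep one point of each orbit of $H$ on $\Omega$, name these $q$ points by constants, and delete the other $d$ points of $\Omega$ from $X$. On pairs of remaining points, $f$ is uniformly random. Exactly $r=s-q^2$ orbits of $H$ on $X^2$ contain no such pair. The values of $f$ on them are independent and uniform, so with probability $1-o(1)$ they are distinct and different from $0$. Name them by constants. Conditioned on these values, the result is a copy of $\cR(n-d-m,m)$.

Every sentence about the semigroup translates effectively into a sentence about this structure, independently of $n$ and $m$. A quantifier becomes a quantifier over each sort together with a finite case distinction over the $d$ deleted points, and the relation $ab=c$ is expressed with $f$ and the constants. By \eqref{e:crit}, Theorem~\ref{t:function} applies along every sequence of central $m$, and hence uniformly.
\hfill$\square$

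\subsection{The axioms}

A \emph{piece} of a structure is a finite substructure $A=(P,Q)$. Thus $P\subseteq X$ and $Q\subseteq B$ contain the constants, and $f(P^2)\subseteq Q$. We write $xy$ for $f(x,y)$ and put
\[
\gamma(A)=|P|+|Q|-1-|P|^2.
\]
If $D$ is generated over $A$ by $i$ elements, then $\gamma(D)\le\gamma(A)+i$. Equality holds exactly when these $i$ elements and the values of $f$ at the new pairs are all distinct and lie outside $A$. We then call $D$ \emph{free} over $A$. In that case an embedding of $A$ extends to a homomorphism on $D$, with arbitrarily prescribed images (of the right sorts) for the $i$ generators.

Let $z$ be an unknown of sort $X$. The \emph{terms} over $A$ are the formal expressions $zz$, $xz$ and $zx$ for $x\in P$, and $b$ for $b\in Q$. An \emph{equation} over $A$ is an unordered pair of distinct terms, not both in $Q$. Its \emph{parameters} are the elements $x$ and $b$ that occur in it. An equation with two distinct parameters has one of the five forms
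\begin{equation}\label{e:forms}
xz=yz,\qquad zx=zy,\qquad xz=zy,\qquad xz=b,\qquad zx=b.
\end{equation}
Let $\nu(e)\in\{0,1,\dots,\infty\}$ be the number of solutions of $e$ in the whole structure, and define
\[
\delta_K(A)=\gamma(A)-2\,\big|\{e \text{ over } A:\nu(e)\le K\}\big|.
\]

Let $A\subseteq D$ be finite structures and let $Z$ be the set of elements of sort $X$ in $D\setminus A$. For $W\subseteq Z$ let $A[W]$ be the substructure generated by $A$ and $W$. The pair $(A,D)$ is \emph{primitive} if
\begin{itemize}
\item $|Z|\ge2$, $D=A[Z]$ and $\gamma(D)=\gamma(A)$, and
\item $\gamma(A[W])>\gamma(A)$ whenever $\emptyset\ne W\subsetneq Z$.
\end{itemize}

The theory $T$ is axiomatised by the following sentences, where $j,l,K\ge0$ are arbitrary integers.
\begin{itemize}
\item[(A1)] In each sort there are $l$ elements such that every piece that contains them and has at most $K$ elements satisfies $\delta_K\ge w+l$.
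\item[(A2)] For each form in \eqref{e:forms} there are $l$ equations of that form, each with two distinct parameters and exactly $j$ solutions, no two of which share a parameter.
\item[(A3)] For each primitive pair $(A,D)$, every embedding of $A$ extends to a homomorphism on $D$ that is injective on the sort $X$.
\end{itemize}

\subsection{The axioms are almost surely true}

Put $\alpha=N/m$, so that $e^{-\alpha}\sim m^{-2}$ and $N=m^{1+o(1)}$.

\begin{lem}\label{l:scarce}
Let $P\subseteq X$ have bounded size and let $i$ and $K$ be fixed. Consider $i$ distinct equations whose parameters of sort $X$ lie in $P$. Their solution sets outside $P$ are independent of the restriction of $f$ to $P^2$. The probability that each of these sets has size at most $K$ is at most $m^{-2i+o(1)}$.
\end{lem}

\noindent
{\bf Proof.}
For $z\notin P$ and $x\in P$, the values $zz$, $xz$ and $zx$ are independent and uniform, also jointly over all such $z$ and $x$, and they are independent of $f$ on $P^2$. A given $z\notin P$ solves a given equation with probability $1/m$, and it solves two given equations with probability at most $m^{-2}$. So it solves at least one of the $i$ equations with probability $i/m+O(m^{-2})$. The probability that at most $iK$ points do so is $O(\alpha^{iK}e^{-i\alpha})$.
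\hfill$\square$

\medskip\noindent
We also need Janson's form of Suen's inequality \cite[Theorem~2]{Jan}. Let $(I_a)$ be a finite family of indicator variables with a dependency graph $\sim$. This means that subfamilies indexed by disjoint sets with no edge between them are independent. Put $E=\sum_a\Ex I_a$, $\Delta=\sum_{\{a,b\}:a\sim b}\Ex I_aI_b$ and $\eta=\max_a\sum_{b\sim a}\Ex I_b$. Then
\begin{equation}\label{e:suen}
\mathbb{P}(\text{all } I_a=0)\le\exp\big(-E+\Delta e^{2\eta}\big).
\end{equation}

\begin{lem}\label{l:axioms}
Each axiom holds in $\cR(N,m)$ with probability $1-o(1)$.
\end{lem}

\noindent
{\bf Proof.}
(A1) Fix $l$ distinct elements of the given sort that are not constants. Consider a finite structure $A=(P,Q)$ with at most $K$ elements, together with $i$ equations over it, where $\gamma(A)-2i<w+l$. There are boundedly many such configurations up to isomorphism. At most $m^{|P|+|Q|-1-w-l+o(1)}$ injections of $A$ respect sorts and constants and cover the $l$ elements. By Lemma~\ref{l:scarce}, each of them is an embedding under which all $i$ equations have at most $K$ solutions with probability at most $m^{-|P|^2-2i+o(1)}$. The expected number of such embeddings is therefore at most $m^{-1+o(1)}$.

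(A2) Let $e$ range over the equations of the given form with two distinct parameters. There are at least a constant times $Nm$ of them, and at most $m^{2+o(1)}$. Let $I_e$ indicate that $e$ has exactly $j$ solutions other than its own parameters, and let $I=\sum_eI_e$. Then $\Ex I_e\sim\pi$, where $\pi=e^{-\alpha}\alpha^j/j!$. Hence $\Ex I\to\infty$ and $\Ex I=m^{o(1)}$.

There are at most $m^{3+o(1)}$ pairs $e\ne e'$ that share a parameter. By Lemma~\ref{l:scarce} they contribute $o(1)$ to $\sum\Ex I_eI_{e'}$. Now let $e$ and $e'$ have no common parameter, and let $P$ be the set of their parameters of sort $X$. Their numbers of solutions outside $P$ are independent, and both equal $j$ with probability $(1+o(1))\pi^2$. A parameter of one equation solves the other with probability $O(1/m)$, and this event depends only on $f$ on $P^2$. So, by Lemma~\ref{l:scarce},
\[
\Ex I_eI_{e'}\le(1+o(1))\pi^2+m^{-5+o(1)}=(1+o(1))\pi^2.
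\]
By Chebyshev's inequality, $I\to\infty$ in probability.

We have seen that with probability $1-o(1)$ no two equations counted by $I$ share a parameter. Also, the expected number of them that are solved by one of their own parameters is $O(\Ex I/m)=o(1)$. This proves (A2).

(A3) Let $(A,D)$ be primitive, with $A=(P,Q)$ and $Z=\{z_1,\dots,z_v\}$. Fix an injection $h$ of $A$ that respects sorts and constants. Choose disjoint sets $X_1,\dots,X_v\subseteq X\setminus h(P)$ of size $(1+o(1))N/v$. For $\bar x\in X_1\times\dots\times X_v$, extend $h$ by $z_i\mapsto x_i$. Call a pair of points of $D$ \emph{new} if it is not in $P^2$. Let $I_{\bar x}$ indicate that new pairs with the same value in $D$ are sent to pairs with the same value, and that new pairs with value $b\in Q$ are sent to pairs with value $h(b)$. If $h$ is an embedding and $I_{\bar x}=1$, we have the required homomorphism.

The conditions that concern only the pairs of $A[W]$ hold with probability $m^{-c(W)}$, where
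\[
c(W)=|W|-\big(\gamma(A[W])-\gamma(A)\big).
\]
Thus $c(Z)=v$, and $c(W)\le|W|-1$ for $\emptyset\ne W\subsetneq Z$. In particular $E\sim(\alpha/v)^v$, which is at least a constant times $\ln^2m$ because $v\ge2$.

Joining distinct tuples that agree in some coordinate gives a dependency graph. If $\bar x$ and $\bar x'$ agree exactly in the coordinates of $W$, then $\Ex I_{\bar x}I_{\bar x'}=m^{-2v+c(W)}$. Hence
\[
\Delta\le\sum_{\emptyset\ne W\subsetneq Z}N^{2v-|W|}m^{-2v+|W|-1}=o(1)
\quad\text{and}\quad\eta\le vN^{v-1}m^{-v}=o(1).
\]
By \eqref{e:suen}, all $I_{\bar x}$ vanish with probability at most $\exp(-E+o(1))$. Since there are only $m^{O(1)}$ maps $h$, this proves (A3).
\hfill$\square$

\subsection{Completeness}

By Lemma~\ref{l:axioms} and compactness, $T$ is consistent and all its consequences are almost surely true. So the next lemma finishes the proof of Theorem~\ref{t:function}.

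In a model of $T$, call an equation \emph{scarce} if it has finitely many solutions. Let $\delta(A)$ be $\gamma(A)$ minus twice the number of scarce equations over $A$. Then $\delta(A)=\delta_K(A)$ for large $K$, so $\delta(A)\ge w$ by (A1) with $l=0$. Call $A$ \emph{closed} if $\delta(D)\ge\delta(A)$ for every piece $D\supseteq A$. Since $\delta$ is integer valued and bounded below, every piece is contained in a closed piece.

Let $A_1\vee A_2$ be the piece generated by $A_1\cup A_2$. Each of its elements outside $A_1\cup A_2$ is the value of $f$ at a pair that lies in neither $A_1$ nor $A_2$. Also, an equation over both $A_1$ and $A_2$ is over $A_1\cap A_2$. Hence
\begin{equation}\label{e:submod}
\delta(A_1\vee A_2)+\delta(A_1\cap A_2)\le\delta(A_1)+\delta(A_2).
\end{equation}

\begin{lem}
Any two $\aleph_0$-saturated models $\cM$ and $\cM^*$ of $T$ are elementarily equivalent. Hence $T$ is complete.
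\end{lem}

\noindent
{\bf Proof.}
Call a map \emph{good} if it is an isomorphism from a closed piece of $\cM$ onto a closed piece of $\cM^*$ and it preserves $\nu$. The piece generated by the constants has $\gamma\le w\le\delta$. So it is freely generated by the constants, has no scarce equation, and is closed. Therefore good maps exist. We show that they form a back-and-forth system.

Let $h:A\to A^*$ be good and let $A'\supsetneq A$ be a closed piece of $\cM$. By symmetry and induction, it suffices to extend $h$ to a good map on some piece $D$ with $A\subsetneq D\subseteq A'$.

\emph{Case 1: some such $D$ has $\delta(D)=\delta(A)$.}
Choose $D$ minimal with this property. It is closed, because $A$ is. We claim that it suffices to extend $h$ to a homomorphism $g:D\to\cM^*$ that is injective on the sort $X$ and that sends the scarce equations over $D$ injectively to equations with the same numbers of solutions. Indeed, the image $D^*$ then satisfies
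\[
\delta(D^*)\le\delta(D)=\delta(A)=\delta(A^*),
\]
and the inequality is strict if $g$ is not injective or if $D^*$ has an additional scarce equation. As $A^*$ is closed, equality holds. So $D^*$ is closed and $g$ is good.

Suppose first that some scarce equation $e$ is over $D$ but not over $A$. Let $i\in\{1,2\}$ be the number of its parameters outside $A$, and let $D_1$ be generated by them over $A$. Then $\delta(A)\le\delta(D_1)\le\delta(A)+i-2$. So $i=2$, the piece $D_1$ is free over $A$, and $e$ is its only new scarce equation. By minimality $D=D_1$. By (A2) there is an equation $e^*$ in $\cM^*$ of the same form, with $\nu(e^*)=\nu(e)$ and with two distinct parameters outside $A^*$. Sending the parameters of $e$ to those of $e^*$ defines $g$.

Now suppose that $D$ has no new scarce equation. Then $\delta-\gamma$ is constant on the pieces between $A$ and $D$. Let $Z$ be the set of elements of sort $X$ in $D\setminus A$. We have $D=A[Z]$, since otherwise $\delta(A[Z])<\delta(A)$. If $|Z|\ge2$, then $(A,D)$ is primitive by the minimality of $D$, and (A3) provides $g$.

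If $Z=\{z_0\}$, then $\gamma(D)=\gamma(A)$ says that there is exactly one coincidence involving the values of the new pairs: two of them are equal, or one of them lies in $A$. This coincidence is an equation $e$ over $A$ that $z_0$ solves. The equations $e$ and $h(e)$ have equally many solutions in all, and equally many inside $A$ and $A^*$ respectively. So $h(e)$ has a solution outside $A^*$, and sending $z_0$ to it defines $g$.

\emph{Case 2: every such $D$ has $\delta(D)>\delta(A)$.}
Choose $a\in A'\setminus A$ and let $D$ be generated by $a$ over $A$. Then $\delta(D)=\delta(A)+1$, so $D$ is free over $A$ and has no new scarce equation. If $D_1\supseteq D$, then \eqref{e:submod} and the closedness of $A'$ give $\delta(D_1)\ge\delta(D_1\cap A')\ge\delta(A)+1$. So $D$ is closed.

Let $l=\delta(A^*)+1$. By (A1) and saturation, $\cM^*$ has elements $a_1,\dots,a_l$ of the same sort as $a$ such that every piece containing all of them has $\delta\ge l$. Suppose that each $a_i$ lay in a piece $D_i\supseteq A^*$ with $\delta(D_i)=\delta(A^*)$. Since $A^*$ is closed, \eqref{e:submod} would give $\delta(D_1\vee\dots\vee D_l)\le\delta(A^*)$, a contradiction. So for some $i$, every piece containing $A^*$ and $a_i$ has $\delta>\delta(A^*)$. The piece generated by $a_i$ over $A^*$ is therefore free over $A^*$, has no new scarce equation, and is closed. Thus $a\mapsto a_i$ extends $h$ to a good map on $D$.
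\hfill$\square$

\section{Unlabelled semigroups}\label{s:unl}

\noindent
It remains to transfer the results to isomorphism types. If $\mathbf{X}\subseteq\bS_n$ is closed under isomorphism, then by the orbit-stabiliser theorem the number of its isomorphism types is
\begin{equation}\label{e:types}
\frac1{n!}\sum_{S\in\mathbf{X}}|\Aut(S)|.
\end{equation}

\medskip\noindent
{\bf Proof of Theorem~\ref{t:nil} in the unlabelled case.}
By Lemma~\ref{l:tame} we need only consider types represented by a tame pair $(S,X)$ with a frame. Given $b\in X$, we can permute the labels of the elements of $X$, keeping those of $Y$, so that the column of $b$ becomes sorted. This does not affect tameness, frames, defects or thinness. So every such type has a representative with a sorted column. When there is a thin column, we can choose the sorted column to be a different one.

Summing Proposition~\ref{p:code} over $t\ge0$ with $j=1$ bounds the number of all types by $\exp(L-n\ln n+O(n\sqrt{\ln n}))$. By Lemma~\ref{l:zero}, summing it over $(t,j)=(0,3),(1,1),(2,1),\dots$ bounds the number of types that are not 3-nilpotent by $\exp(L-3n\ln n+O(n\sqrt{\ln n}))$. Dividing \eqref{e:total} and \eqref{e:lower} by $n!$ gives matching lower bounds for both numbers.
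\hfill$\square$

\medskip\noindent
{\bf Proof of Theorem~\ref{t:hier} in the unlabelled case.}
By \eqref{e:types} we must give each labelled semigroup the weight $|\Aut(S)|$. By Lemma~\ref{l:support} there is $p_0$ such that the semigroups whose automorphism group moves more than $p_0$ points have negligible total weight. All other weights are at most $p_0!$, so the sets that were negligible in the labelled case remain so. The semigroups whose automorphism group is a copy of $H_i$ all have weight $|H_i|$. Hence their limiting probability is proportional to $|H_i|/|\Nor(H_i)|$, and they satisfy the same zero-one law as in the labelled case.
\hfill$\square$

\medskip\noindent
{\bf Proof of Theorem~\ref{t:01}.}
Apply Theorem~\ref{t:hier} to the class of all finite permutation groups. Then $l=1$ and $H_1$ is trivial. This gives rigidity and the two zero-one laws, with the same almost sure theory. The asymptotic formulas follow from \eqref{e:total}, \eqref{e:types} and rigidity. Finally, a sentence is almost surely true exactly when its translation follows from the complete, recursively axiomatised theory $T$ with $q=r=0$. So the almost sure theory is decidable.
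\hfill$\square$

\end{document}
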